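\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tv}{d_{\mathrm{TV}}}
\title[A quadratic bound for sets with no unique sums]{A Quadratic Lower Bound for Sets with No Unique Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
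\subjclass[2020]{11B13, 11B34}
\keywords{Unique sums, finite abelian groups, dissociated sets, entropy, iterated sumsets}
\begin{document}
\begin{abstract}
Write $m(p)$ for the smallest cardinality of a nonempty set
$A\subseteq\F_p$ such that no element of $A+A$ comes from just one
unordered pair. We show that
\[
 m(p)\ge2^{-376}(\log p)^2
\]
for every odd prime $p$. Together with Bedert's upper bound this gives
$m(p)=\Theta((\log p)^2)$, which is the order of magnitude asked for in
Problem~27 of Green's list. The best previous lower bound, due to Hou and
Yang, had order $(\log p/\log\log p)^2$. Our estimate holds in every finite
abelian group, with $p$ the least prime divisor of the order. An entropy
increment bounds the additive dimension of a set with few unique sums,
losing only a power of the logarithm of a sumset growth ratio. An induction
on the length of sums then feeds this bound back into the growth ratio and
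reduces the loss to a constant.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
Let $G$ be a nontrivial finite abelian group and let $A\subseteq G$. A
\emph{repair} in $A$ of an unordered pair $\{x,y\}$ is an unordered pair
$\{c,d\}$ of elements of $A$ with
\[
 c+d=x+y,\qquad \{c,d\}\ne\{x,y\}.
\]
The two entries of a pair may be equal. A nonempty set $A$ has \emph{no
unique sums}, or is \emph{NUS}, if each pair of its elements has a repair
in $A$. For $|G|\ge3$ the whole group is NUS, and we let $m(G)$ be the
least size of an NUS subset. We abbreviate $m(\F_p)$ to $m(p)$.

The problem of estimating $m(p)$ was raised by Kopparty
(see~\cite{Bedert}) and is Problem~27 in Green's list~\cite{Green}. The
bound $m(p)\gg\log p$ is classical; see Browkin, Divi\v s and
Schinzel~\cite{BDS}, and Lev~\cite{Lev} for general groups.
Bedert~\cite{Bedert} proved that $m(p)/\log p\to\infty$ and that
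$m(p)\ll(\log p)^2$. Cao and Yuan~\cite{CY} raised the lower bound to
$m(p)\gg\log p\log\log p$ and reduced the constant in the upper bound. The
lower bounds of these two papers extend to $m(G)$, with $p$ the least prime
divisor of $|G|$. Most recently, Hou and
Yang~\cite[Theorems~1.1 and~1.2]{HY} obtained
\begin{equation}\label{eq:HY}
 2^{-80}\left(\frac{\log p}{\log\log p}\right)^2\le m(p)
 \le\frac{(\log p)^2}{2(\log3)^2}
 +\left(\frac1{4\log3}+o(1)\right)\frac{(\log p)^2}{\log\log p}
\end{equation}
for large primes $p$. They asked whether $m(p)\gg(\log p)^2$
\cite[Question~5.1]{HY}.

We answer this question affirmatively, in all finite abelian groups.

\begin{theorem}\label{thm:main}
Let $G$ be a nontrivial finite abelian group and let $p$ be the least prime
divisor of $|G|$. Every NUS set $A\subseteq G$ satisfies
\[
 |A|\ge2^{-376}(\log p)^2.
\]
\end{theorem}

The gain over \eqref{eq:HY} is in the order of growth. We have made no
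effort to obtain a good numerical constant.

\begin{corollary}\label{cor:order}
For odd primes $p$,
\[
 m(p)=\Theta\bigl((\log p)^2\bigr).
\]
More generally, $m(G)=\Theta((\log p)^2)$, with absolute implied constants,
whenever $|G|>1$ is odd and has least prime divisor $p$.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} is the lower bound. Since $G$ has a subgroup of
order $p$, we have $m(G)\le m(p)$, and $m(p)\ll(\log p)^2$
by~\cite{Bedert}.
\end{proof}

\subsection{Outline of the lower-bound argument}
Put $n=|A|$. After a translation, $0\in A$ and the sumsets $tA$ cover a
nontrivial subgroup within logarithmically many steps. It therefore
suffices to prove that $\log|tA|$ is $O(\sqrt n)$ at $t\approx\sqrt n$ and
grows slowly afterwards.

We do this by double counting. For a sum $s$ which needs exactly $k$ terms,
let $N(s)$ consist of the elements used in at least one of its $k$-term
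representations. If these sets are large, there are few such sums. We need
only count \emph{rigid} sums, whose shortest representations have no
repeated term. Suppose that $s$ is rigid and $|N(s)|\le b^2$, with $b$ much
smaller than $k$. Then $N(s)$ has a subset $N$ in which almost all pairs
can be repaired and which contains $k/2$ dissociated elements.

The central estimate, Theorem~\ref{thm:compression}, bounds the size
$\dim N$ of the largest dissociated subset of such a set. For any nonempty
$F$ and any $K\ge3$,
\begin{equation}\label{eq:outline}
 |F+(N\cup\{0\})|\le K|F|
 \quad\Longrightarrow\quad
 \dim N\ll(\log K)^7(b+\log|F|).
\end{equation}
The choice $F=\{0\}$ loses a power of $\log b$. We choose $F=iA$ with
$i<b$ instead. The growth of these shorter sumsets is known by induction
on $k$, and it allows $K=(k/b)^{O(1)}$. Thus \eqref{eq:outline} reads
\[
 k/b\ll\bigl(\log(k/b)\bigr)^8,
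\]
and $k/b$ is bounded by an absolute constant.

Working with dissociated subsets follows Bedert~\cite{Bedert}. The proof of
\eqref{eq:outline} proceeds in rounds and takes its combinatorial plan from
Hou and Yang~\cite{HY}: large clusters are few, two small clusters have a
pair whose repairs leave them, and one sample of square-root size makes
many of these repairs usable. Their measure of progress is the number of
clusters, so they need $O(\log n)$ rounds. Ours is the entropy of a mixture
of translates of $F$. It ranges over an interval of length $\log K$ and
increases by a constant per round, so $O(\log K)$ rounds are enough.

The following symbols keep their meaning throughout the proof.
\[
\begin{array}{c|l}
\text{quantity}&\text{meaning}\\ \hline
p&\text{least prime divisor of }|G|\\
n&\text{size of the NUS set }A\\
k&\text{length of a rigid sum}\\
b&\text{bound for }\sqrt{|N|}\text{ and for the number of unrepaired pairs at a point}\\
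K&\text{bound for the growth ratio of the auxiliary set }F\\
R&\text{number of rounds, of order }\log K.
\end{array}
\]

\subsection{Organization and notation}
Section~\ref{sec:sums} treats shortest sums and proves a rectangle lemma.
Section~\ref{sec:sampling} constructs the shared sample and the smoothing
measures. These are combined in Section~\ref{sec:compression} to
give~\eqref{eq:outline}. The induction and the proof of
Theorem~\ref{thm:main} are in Section~\ref{sec:lower}.

Logarithms and the Shannon entropy $H$ are to base $\ee$ unless a base is
shown. For real $t\ge0$, $tA$ is the set of sums of $\lfloor t\rfloor$
elements of $A$; in particular $tA=\{0\}$ for $t<1$. A set is
\emph{dissociated} if its subsets have pairwise different sums. We say that
$N$ has \emph{defect at most $b$} if, for each $y\in N$, there are at most
$b$ elements $x\in N$ such that $\{x,y\}$ has no repair in $N$. A
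\emph{terminal component} of a finite digraph is a strongly connected
component which no arc leaves.

For probability measures on $G$, put
$\tv(\sigma,\tau)=\frac12\sum_x|\sigma(x)-\tau(x)|$. This distance is
jointly convex and does not increase under convolution. There is a coupling
of $\sigma$ and $\tau$ in which the two variables agree with probability
$1-\tv(\sigma,\tau)$. Pinsker's inequality
$D(\sigma\Vert\tau)\ge2\tv(\sigma,\tau)^2$
\cite[Lemma~11.6.1]{CT}, applied to each of two measures and their average,
gives
\begin{equation}\label{eq:pinsker}
 H\Bigl(\frac{\sigma+\tau}2\Bigr)
 \ge\frac{H(\sigma)+H(\tau)}2+\frac12\tv(\sigma,\tau)^2.
\end{equation}
Apart from these facts and the minimax theorem for finite games, the proof
of Theorem~\ref{thm:main} is self-contained.

\section{Shortest sums and common corners}\label{sec:sums}
The first lemma is a variant of Bedert's weight compression for balanced
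sets~\cite[Section~4]{Bedert}, with the same weights. We need a bound on
the number of summands, so we give the proof.

\begin{lemma}[Logarithmic diameter]\label{lem:diameter}
Every NUS set has a translate $A$ such that $0\in A$ and
$|(\log_2q)A|\ge q$ for some integer $q\ge p$.
\end{lemma}
\begin{proof}
For each point $a$, fix a repair $\{a',a''\}$ of $\{a,a\}$ and draw arcs
from $a$ to $a'$ and $a''$. By cancellation, neither arc is a loop. Let $B$
be a terminal component, so $|B|\ge2$, and translate so that $0\in B$. The
subgroup generated by $B$ has some order $q\ge p$. Give $a\in B$ the weight
$w(a)=2^{-d(a)}$, where $d(a)$ is the directed distance from $a$ to $0$.
If $a\ne0$, one of $a',a''$ is closer to $0$, and hence
$w(a')+w(a'')>2w(a)$.

Let $s$ lie in the subgroup. Consider the expressions of $s$ as a sum of
elements of $B$ with the least possible number $t$ of terms, and call those
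of greatest total weight optimal. No term of an optimal expression is zero.
No term is repeated either, since replacing $a+a$ by $a'+a''$ would
increase the weight.

Suppose two different sets of terms in an optimal expression have the same
sum. After deleting their common terms they are disjoint. They have the
same size, since otherwise exchanging one for the other would shorten the
expression. Replacing the lighter set by a second copy of the heavier one
(either one, in case of a tie) gives an optimal expression with a repeated
term, which is impossible. Thus the terms are dissociated and $2^t\le q$.
As $0\in A$, we obtain $s\in(\log_2q)A$.
\end{proof}

\begin{definition}
Let $0\in A\subseteq G$, and let $s$ lie in the subgroup generated by $A$.
The \emph{length} of $s$ is the least integer $k\ge0$ with $s\in kA$. A
\emph{shortest representation} of $s$ is a multiset of $k$ elements of $A$
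with sum $s$. Let $N(s)$ be the set of elements that occur in some shortest
representation. We call $s$ \emph{rigid} if no shortest representation has
a repeated term, and write $r_k$ for the number of rigid elements of
length~$k$. Thus $r_0=1$.
\end{definition}

\begin{lemma}[Rigid sums]\label{lem:rigid}
Let $A$ be an NUS set with $0\in A$ and $|A|=n$.
\begin{enumerate}
\item[(i)] If $s$ is rigid of length $k$, each of its shortest
representations is a dissociated set. For $a\in N(s)$, the element $s-a$ is
rigid of length $k-1$, and $N(s-a)\subseteq N(s)$.
\item[(ii)] For $k\ge1$, the sum of $|N(s)|$ over the rigid $s$ of length
$k$ is at most $nr_{k-1}$.
\item[(iii)] For real $t\ge0$, we have $|tA|\le|(t/2)A|\sum_{k\le t}r_k$.
\item[(iv)] If $s$ is rigid of length $k$ and $|N(s)|\le b^2$, where
$b\ge1$, then some $N\subseteq N(s)$ has defect at most $b$ and
$\dim N\ge k-b$.
\end{enumerate}
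\end{lemma}
\begin{proof}
(i) Suppose two disjoint sets of terms, not both empty, have the same sum.
They have equal sizes, because the representation is shortest. Replacing
one by a copy of the other contradicts rigidity. Next, $s-a$ has length
exactly $k-1$, and appending $a$ to any of its shortest representations
gives one of $s$. This proves the remaining claims.

(ii) The map $(s,a)\mapsto(s-a,a)$, for $a\in N(s)$, is injective. Now
use~(i).

(iii) A nonrigid element of length $k$ equals $s'+2a$, where $a\in A$ and
$s'$ has length $k-2$. By iteration, every element of $tA$ equals $s''+2z$,
where $s''$ is rigid of length at most $t$ and $z\in(t/2)A$.

(iv) Start from $s'=s$. As long as some $y\in N(s')$ has
$|N(s')\setminus N(s'-y)|>b$, replace $s'$ by $s'-y$. There are at most $b$
replacements. Put $N=N(s')$ for the final $s'$, so that $\dim N\ge k-b$
by~(i). Given $y\in N$, all but at most $b$ elements $x\in N$ belong to
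$N(s'-y)$. For each such $x$, some shortest representation of $s'$ has $x$
and $y$ as two of its terms. Replacing them by a repair in $A$ gives another
shortest representation, so this repair lies in $N$.
\end{proof}

If $B$ and $T$ are nonempty and small compared with $\log p$, some pair in
$B\times T$ has a sum which no other pair there has; see~\cite{BDS,Lev,LS}
and the clean rectangle lemma~\cite[Lemma~2.3]{HY}. In a set of positive
defect, that pair might have no repair. To make use of the bound on the
defect, we need to keep its endpoint in $T$ fixed while $B$ varies. The
proof runs a rotor-router walk, a process surveyed in~\cite{Rotor}.

\begin{lemma}[Common corner]\label{lem:corner}
Let $b\ge1$ be an integer with $\ee^{5b}<p$. Let $T\subseteq G$ satisfy
$1\le|T|\le b$, and let $B\subseteq G$ be a random set with
$1\le|B|\le b$. Then there is $y\in T$ for which the following holds with
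probability at least $1/2$: for some $x\in B$, the only pair in $B\times T$
with sum $x+y$ is $(x,y)$.
\end{lemma}
\begin{proof}
Say that $B$ \emph{absorbs} $y$ if there is no such $x$. Suppose that every
$y\in T$ is absorbed with probability greater than $1/2$. By averaging, for
any subset of $T$ there is a value of $B$ which absorbs at least half of
it. Hence there are a partition $T=T_0\cup T_1\cup\cdots$ into nonempty
sets and values $B_0,B_1,\ldots$ of $B$ such that $|T_i|\le2^{-i}b$ and
$B_i$ absorbs every element of $T_i$.

\medskip\noindent\emph{A periodic sumset.}
For $y\in T_i$ choose maps $f_y\colon B_i\to B_i$ and
$g_y\colon B_i\to T\setminus\{y\}$ with
\[
 x+y=f_y(x)+g_y(x)\qquad(x\in B_i).
\]
Let $C_y\subseteq B_i$ be a cycle of $f_y$. Draw an arc from $y$ to
$g_y(x)$ for each $x\in C_y$, and let $T'$ be a terminal component. There
are no loops, so $|T'|\ge2$. Consider the sumset
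$\Sigma=\sum_{z\in T'}C_z$.

A state consists of a position $y\in T'$ and an element $x_z\in C_z$ for
every $z\in T'$. A step simultaneously replaces $x_y$ by $f_y(x_y)$ and the
position by $g_y(x_y)$. It preserves $y+\sum_zx_z$. Start from any state
and continue forever. If a position $z$ occurs infinitely often, then $x_z$
goes round $C_z$ infinitely often, so every out-neighbour of $z$ also
occurs infinitely often. By strong connectivity, every position in $T'$ is
reached. Therefore
\[
 y+\Sigma\subseteq y'+\Sigma\qquad(y,y'\in T').
\]
Taking $y\ne y'$, we see that $\Sigma$ is a nonempty union of cosets of a
nontrivial subgroup. Thus $|\Sigma|\ge p$.

\medskip\noindent\emph{Counting its elements.}
The summands indexed by $T'\cap T_i$ form a multiset of at most $|T_i|$
elements of $B_i$. The number of such multisets is at most
$\binom{b+|T_i|}{|T_i|}\le(2\ee b/|T_i|)^{|T_i|}$. Since
$t\log(2\ee b/t)$ increases on $(0,b]$,
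\[
 \log|\Sigma|\le\sum_{i\ge0}2^{-i}b\log(2^{i+1}\ee)
 =(2+4\log2)b<5b.
\]
This contradicts $\ee^{5b}<p$.
\end{proof}

\section{Shared samples and smoothing measures}\label{sec:sampling}
A \emph{seminorm} on $G$ is a nonnegative function with $\norm0=0$,
$\norm{-u}=\norm u$ and $\norm{u+v}\le\norm u+\norm v$. For
$V\subseteq G$, let $[V]$ be the set of sums of at most three elements of
$V\cup(-V)$. It is symmetric and contains $0$.

The next lemma adapts the shared samples of~\cite[Section~3]{HY} to the
balls of a seminorm. One distribution of samples works for every point,
which will let us choose the samples of different rounds independently.

\begin{lemma}[Escape sample]\label{lem:sample}
Let $b\ge1$ be an integer with $\ee^{5b}<p$, and let $N\subseteq G$ have
size at most $b^2$ and defect at most $b$. Fix a seminorm and $\rho>0$.
There is a random set $V\subseteq N$ with $|V|\le3b$ and the following
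property. For each $x\in N$ with $\norm x>\rho$, with probability at least
$1/64$ there are $c\in N\cup\{0\}$ and $v\in[V]$ such that
\begin{equation}\label{eq:serve}
 \norm{c-x}>\rho,\qquad\norm{c-x-v}\le3\rho.
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $N^+=\{x\in N:\norm x>\rho\}$ is nonempty. Say that $V$
\emph{serves} $x\in N^+$ if \eqref{eq:serve} has a solution. Taking $c=0$
shows that
\begin{equation}\label{eq:anchor}
 V\text{ serves }x\quad\text{whenever }\norm{x-v}\le3\rho
 \text{ for some }v\in[V].
\end{equation}
By the minimax theorem it is enough to find, for each probability measure
$\mu$ on $N^+$, one set $V\subseteq N$ with $|V|\le3b$ which serves points
of total measure at least $1/64$.

\medskip\noindent\emph{Reduction to small isolated balls.}
Put $B_x=\{c\in N:\norm{c-x}\le\rho\}$. Call $x$ \emph{isolated} if no
$c\in N$ has $\rho<\norm{c-x}\le3\rho$. A point which is not isolated is
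served by every $V$, with $v=0$. Take a maximal disjoint family of balls
$B_x$ with more than $b$ elements. It has at most $b$ members. Every $x$
with $|B_x|>b$ is within $2\rho$ of one of their centres, so the set of
centres serves all of $N^+$ outside
\[
 I=\{x\in N^+:x\text{ is isolated and }|B_x|\le b\}.
\]
We are finished unless $\mu(I)\ge1/2$. In that case replace $\mu$ by its
conditioning on $I$. It now suffices to serve measure $1/32$.

For $z\in I$, apply Lemma~\ref{lem:corner} with $T=B_z$ and $B=B_x$, where
$x$ has law $\mu$. Let $y_z\in B_z$ be the resulting point. Call
$(x,z)\in I^2$ \emph{good} if there is $x'=x'(x,z)\in B_x$ such that
$(x',y_z)$ is the only pair in $B_x\times B_z$ with its sum. The good pairs
have $\mu\times\mu$-measure at least $1/2$.

\medskip\noindent\emph{Pairs without a repair.}
Suppose that the good pairs for which $\{x',y_z\}$ has no repair in $N$
have measure at least $1/4$. Fix a $z$ for which the corresponding $x$ have
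measure at least $1/4$. Their points $x'$ lie in the set $V$ of elements of
$N$ whose pair with $y_z$ has no repair in $N$. We have $|V|\le b$, and $V$
serves these $x$ by~\eqref{eq:anchor}.

We may therefore assume that good pairs of measure at least $1/4$ have a
repair $\{c,d\}$ in $N$. Fix one for each such pair. We claim that
\begin{equation}\label{eq:escape}
 c\notin B_x\quad\text{and}\quad d\notin B_x.
\end{equation}
If $c\in B_x$, then $d-z=(y_z-z)+(x'-c)$ has seminorm at most $3\rho$.
Since $z$ is isolated, $d\in B_z$. Goodness forces $(c,d)=(x',y_z)$, which
is not a repair. The same applies to $d$.

\medskip\noindent\emph{Concentrated repairs.}
Let $M_x$ be the set of elements that occur in the fixed repair for $(x,z)$
for a set of $z$ of measure at least $1/b$. Then $|M_x|\le2b$. Suppose that
the pairs with $c,d\in M_x$ have measure at least $1/8$. Fix an $x$ for
which the corresponding $z$ have measure at least $1/8$, and put
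$V=M_x\cup B_x$. Then $|V|\le3b$, and each of these $z$ has
$y_z=c+d-x'\in[V]$. So $V$ serves them by~\eqref{eq:anchor}.

\medskip\noindent\emph{Spread repairs.}
In the remaining case there is a set $\mathcal S$ of good pairs, of measure
at least $1/8$, whose repairs can be labelled so that
$d=d(x,z)\notin M_x$. Put
\[
 \pi_x(a)=\mu\{z:(x,z)\in\mathcal S,\ d(x,z)=a\}<1/b,
 \qquad\alpha_x=\sum_a\pi_x(a).
\]
The $\mu$-average of $\alpha_x$ is at least $1/8$. Choose
$z_1,\ldots,z_b$ with law $\mu$ and $a_1,\ldots,a_b$ uniformly in $N$, all
independently, and let
\[
 V=\{y_{z_1},\ldots,y_{z_b},a_1,\ldots,a_b\}.
\]
Fix $x$ and let $D_x=\{d(x,z_i):(x,z_i)\in\mathcal S\}$, a set of size at
most $b$. The inequality $1-(1-t)^b\ge bt/2$, valid for $0\le t\le1/b$,
gives
\[
 \E|D_x|=\sum_a\bigl(1-(1-\pi_x(a))^b\bigr)\ge\frac{b\alpha_x}2.
\]
It also shows that, given $D_x$, some $a_j$ lies in $D_x$ with probability
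at least
\[
 1-(1-|D_x|/b^2)^b\ge\frac{|D_x|}{2b}.
\]
So with probability at least $\alpha_x/4$ there is an $i$ with
$(x,z_i)\in\mathcal S$ and $d=d(x,z_i)\in V$. Let $c$ be the other entry of
that repair and put $v=y_{z_i}-d\in[V]$. Then $c-x-v=x'-x$ has seminorm at
most $\rho$, and $\norm{c-x}>\rho$ by~\eqref{eq:escape}. Thus $V$
serves~$x$. The expected measure served is at least $1/32$, and some
realization of $V$ achieves this.
\end{proof}

Our seminorms will record how nearly a probability measure is invariant
under translation.

\begin{definition}
A \emph{smoothing of cost $h$} is a random probability measure $S$ on $G$
which takes finitely many values, each supported on at most $\ee^h$ points.
Its seminorm is
\[
 \norm u_S=\E\,\tv(S,\delta_u*S).
\]
\end{definition}

Note that $\norm\cdot_S$ is not random: it depends only on the law of $S$.
The following lemma is a form of Chang's theorem~\cite{Chang} for symmetry
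sets; compare Sanders~\cite[Proposition~4.1]{Sanders} and Shkredov and
Yekhanin~\cite{SY}. We include the usual Riesz product argument.

\begin{lemma}[Dissociated almost-periods]\label{lem:chang}
Let $S$ be a smoothing of cost $h$. If $\Lambda$ is dissociated and
$\norm a_S\le1/10$ for all $a\in\Lambda$, then $|\Lambda|\le5h$.
\end{lemma}
\begin{proof}
Choose a value $\sigma$ of $S$ with
$\sum_{a\in\Lambda}\tv(\sigma,\delta_a*\sigma)\le|\Lambda|/10$. For a
character $\chi$ of $G$ put
\[
 w(\chi)=\Bigl|\sum_x\sqrt{\sigma(x)}\,\chi(x)\Bigr|^2,
 \qquad
 \Pi(\chi)=\prod_{a\in\Lambda}\Bigl(1+\frac12\operatorname{Re}\chi(a)\Bigr).
\]
Write $\E_\chi$ for the uniform average over characters. Cauchy--Schwarz
gives $w\le\ee^h$, and dissociativity gives $\E_\chi\Pi=1$. By
orthogonality, $\E_\chi w=1$ and
\[
 \E_\chi w(\chi)\chi(a)=\sum_x\sqrt{\sigma(x)\sigma(x+a)}
 \ge1-\tv(\sigma,\delta_a*\sigma).
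\]
Apply Jensen's inequality with the density $w$, and use
$\log(1+t/2)\ge t/2-1/4$ for $|t|\le1$. This yields
\[
 h\ge\log\E_\chi(w\Pi)\ge\E_\chi(w\log\Pi)
 \ge\Bigl(\frac9{20}-\frac14\Bigr)|\Lambda|=\frac{|\Lambda|}5.\qedhere
\]
\end{proof}

We next show that a shift which can be realized with constant probability
can be made into a very accurate almost-period. The extra cost is
polynomial in the number of binary digits of accuracy, and the old
smoothing is used only once. The device of repeating an experiment at each
dyadic dilation is analogous to Kitaev's phase estimation~\cite{Kitaev}.

\begin{lemma}[Binary amplification]\label{lem:amplify}
Let $S$ and $P$ be smoothings of costs $h$ and $h'$, and let $\ell\ge1$ be
an integer. There is a smoothing $S'$ of cost $h+6\ell^2h'$, with
$\norm\cdot_{S'}\le\norm\cdot_S$, such that the following holds for all
$u\in G$ and $\rho\ge0$. Suppose there are random variables $Z,Z'$, defined
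jointly with $P$ and each having conditional law $P$ given $P$, such that
\begin{equation}\label{eq:coupling}
 \Pr\bigl(\norm{Z'-Z-u}_S\le\rho\bigr)\ge\frac14.
\end{equation}
Then $\norm u_{S'}\le\ell\rho+2^{1-\ell}$.
\end{lemma}
\begin{proof}
For $0\le i<\ell$ and $1\le m\le6\ell$, take copies $P_{i,m}$ of $P$,
independent of one another and of $S$. Given these measures, draw $Y_{i,m}$
from $P_{i,m}$ independently and put $Y=\sum_{i,m}2^iY_{i,m}$. Let $S'$ be
the convolution of $S$ with the conditional law of $Y$ given the $P_{i,m}$.
It has the stated cost and satisfies $\norm\cdot_{S'}\le\norm\cdot_S$. Its
definition does not involve $u$ or $\rho$.

\medskip\noindent\emph{Extracting a binary counter.}
Suppose that \eqref{eq:coupling} holds. Take copies
$(P_{i,m},Z_{i,m},Z'_{i,m})$ of $(P,Z,Z')$ and fair bits
$\varepsilon_{i,m}\in\{0,1\}$, independent of one another and of $S$. We
may realize $Y_{i,m}$ as
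\[
 Y_{i,m}=Z_{i,m}+\varepsilon_{i,m}(Z'_{i,m}-Z_{i,m}).
\]
Outside an event of probability at most $\ell(3/4)^{6\ell}\le2^{-\ell}$,
each $i$ has a first index $m(i)$ for which
\[
 w_i=Z'_{i,m(i)}-Z_{i,m(i)}-u
 \quad\text{satisfies}\quad\norm{w_i}_S\le\rho.
\]
Condition on all the triples, with values outside the exceptional event,
and on all bits except the $\varepsilon_i=\varepsilon_{i,m(i)}$. Then
\[
 Y=y+Ju+\eta(J),\qquad
 J=\sum_i2^i\varepsilon_i,\qquad\eta(J)=\sum_i2^i\varepsilon_iw_i,
\]
where $y$ and the $w_i$ are fixed and $J$ is uniform on
$\{0,\ldots,2^\ell-1\}$. The law of $S$ is unaffected by this conditioning.

\medskip\noindent\emph{Advancing the counter.}
Convolving $S$ with the conditional laws of $Y+u$ and $Y$ gives
\[
 2^{-\ell}\sum_J\delta_{y+(J+1)u+\eta(J)}*S
 \quad\text{and}\quad
 2^{-\ell}\sum_J\delta_{y+Ju+\eta(J)}*S.
\]
Match term $J$ of the first sum with term $J+1$ of the second, leaving one
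term of each unmatched. The distance between the two measures, averaged
over $S$, is at most
\[
 2^{-\ell}+2^{-\ell}\sum_{J=0}^{2^\ell-2}\norm{\eta(J+1)-\eta(J)}_S.
\]
As $J$ runs through its range, digit $i$ changes fewer than $2^{\ell-i}$
times. Each change contributes at most $2^i\rho$ to the sum. The expression
is therefore at most $2^{-\ell}+\ell\rho$. By convexity of $\tv$, removing
the conditioning and allowing for the exceptional event gives
$\norm u_{S'}\le\ell\rho+2^{1-\ell}$.
\end{proof}

\section{Entropy compression with an auxiliary set}\label{sec:compression}
We now construct a smoothing of small cost for which all the points of $N$
are almost-periods. This bounds the dimension of $N$.

\begin{theorem}\label{thm:compression}
Let $b\ge1$ be an integer with $\ee^{5b}<p$, and let $N\subseteq G$ have
size at most $b^2$ and defect at most $b$. Put $N_0=N\cup\{0\}$. If
$F\subseteq G$ is nonempty and $|F+N_0|\le K|F|$, where $K\ge3$, then
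\[
 \dim N\le2^{77}(\log K)^7\bigl(b+\log|F|\bigr).
\]
\end{theorem}
\begin{proof}
Set
\[
 R=\lceil2^{10}\log K\rceil,\qquad\ell=R^2,\qquad\gamma=2^{-9},
 \qquad\rho_j=(13\ell)^j2^{-\ell},
\]
and $h=\log|F|+3bR\log(24R)$. Then $2^{10}\le R\le2^{11}\log K$ and
$\gamma R\ge2\log K$.

\medskip\noindent\emph{Step 1: the potential and the invariant.}
Let $\phi$ be the uniform measure on $F$. For each nonempty
$X\subseteq N_0$, fix a probability measure $\nu_X$ on $X$ which maximizes
the entropy of $\sigma_X=\nu_X*\phi$. Point masses are among the
candidates, and $\sigma_X$ is supported on $F+N_0$. Hence
\begin{equation}\label{eq:range}
 0\le H(\sigma_X)-\log|F|\le\log K.
\end{equation}
Define
\[
 \Phi(X)=H(\sigma_X)-\log|F|+\gamma R\,\one_{\{0\in X\}}.
\]
If $X\cup X'\subseteq X''$, then $(\nu_X+\nu_{X'})/2$ is a candidate for
$\nu_{X''}$, and \eqref{eq:pinsker} gives
\begin{equation}\label{eq:mix}
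 \Phi(X'')\ge\frac{\Phi(X)+\Phi(X')}2
 +\frac12\tv(\sigma_X,\sigma_{X'})^2.
\end{equation}

After $j$ rounds we shall have a smoothing $S_j$ of cost $6\ell^2hj$, with
seminorm $\norm\cdot_j$, and independent random sets
$V_1,\ldots,V_j\subseteq N$ of size at most $3b$. They determine the random
sets
\[
 U_j=[V_1]+\cdots+[V_j],\qquad
 E_j=\{w:\norm w_j\le\rho_j\}+U_j,\qquad
 X_j(x)=(x+E_j)\cap N_0.
\]
Both $U_j$ and $E_j$ are symmetric and contain $0$, so $x\in X_j(x)$ for
$x\in N_0$. The seminorm is deterministic, so the only randomness in these
sets comes from $V_1,\ldots,V_j$. The invariant is
\begin{equation}\label{eq:invariant}
 \E\,\Phi(X_j(x))\ge\gamma j\qquad(x\in N_0).
\end{equation}
For $j=0$ it holds with $S_0=\delta_0$ and $U_0=\{0\}$.

\medskip\noindent\emph{Step 2: the next smoothing.}
Suppose that $j\le R$ rounds are complete. Given $V_1,\ldots,V_j$, let
$\beta_j$ be the law of
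\[
 \sum_{i\le j}\sum_{v\in V_i}n_{i,v}v,
\]
where the $n_{i,v}$ are independent and uniform on $\{1,\ldots,24R\}$.
Translation by one element of $\pm V_i$ moves $\beta_j$ a distance at most
$1/(24R)$. An element of $U_j-U_j$ is a sum of at most $6R$ such elements,
so
\begin{equation}\label{eq:box}
 \tv(\beta_j,\delta_v*\beta_j)\le\frac14\qquad(v\in U_j-U_j).
\end{equation}
The random measure $P_j=\phi*\beta_j$ is a smoothing of cost $h$. Let
$S_{j+1}$ be the smoothing which Lemma~\ref{lem:amplify} produces from
$S_j$, $P_j$ and $\ell$. It has cost $6\ell^2h(j+1)$, and
$\norm\cdot_{j+1}\le\norm\cdot_j$.

For $x,c\in N_0$ put
$\Delta(x,c)=\E\,\tv(\sigma_{X_j(x)},\sigma_{X_j(c)})$. We claim that
\begin{equation}\label{eq:separate}
 \Delta(x,c)\le\frac12
 \quad\Longrightarrow\quad\norm{x-c}_{j+1}\le4\ell\rho_j.
\end{equation}
Given $V_1,\ldots,V_j$, couple $\sigma_{X_j(x)}$ and $\sigma_{X_j(c)}$
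optimally, and split each of the two variables into its two summands
according to their conditional law. This produces pairs $(a,f)$ and
$(a',f')$ with conditional laws $\nu_{X_j(x)}\times\phi$ and
$\nu_{X_j(c)}\times\phi$. The overall probability that $a+f=a'+f'$ is
$1-\Delta(x,c)\ge1/2$. Write
\[
 a=x+w+v,\qquad a'=c+w'+v',
\]
with $\norm w_j,\norm{w'}_j\le\rho_j$ and $v,v'\in U_j$. Given everything
chosen so far, \eqref{eq:box} lets us choose $g$ and $g'$, each with law
$\beta_j$, such that $g'=g-(v-v')$ with probability at least $3/4$.

Given $V_1,\ldots,V_j$, the law of $g$ does not depend on $f$, and that of
$g'$ does not depend on $f'$. So $Z=f+g$ and $Z'=f'+g'$ both have
conditional law $P_j$. With probability at least $3/8$ both couplings
succeed, and then
\[
 Z'-Z-(x-c)=w-w',\qquad\norm{w-w'}_j\le2\rho_j.
\]
Lemma~\ref{lem:amplify} gives
$\norm{x-c}_{j+1}\le2\ell\rho_j+2^{1-\ell}\le4\ell\rho_j$, which
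proves~\eqref{eq:separate}.

\medskip\noindent\emph{Step 3: the entropy increment.}
Suppose now that $j<R$. Apply Lemma~\ref{lem:sample} to $\norm\cdot_{j+1}$
with $\rho=4\ell\rho_j$. Let $V_{j+1}$ be the resulting random set, drawn
independently of $V_1,\ldots,V_j$. Note that $3\rho+\rho_j\le\rho_{j+1}$.

Fix $x\in N_0$. If $\norm x_{j+1}\le\rho$, then $0\in X_{j+1}(x)$ always,
and $\Phi(X_{j+1}(x))\ge\gamma R\ge\gamma(j+1)$. Otherwise $x\in N$. Define
$c\in N_0$ as a function of $V_{j+1}$ alone: take it from a solution
of~\eqref{eq:serve} if there is one, and put $c=x$ if there is none. In
either case $c-x$ is the sum of an element of $[V_{j+1}]$ and an element
$w$ with $\norm w_{j+1}\le3\rho$. It follows that
\[
 X_j(x)\cup X_j(c)\subseteq X_{j+1}(x).
\]

Condition on $V_{j+1}$. This fixes $c$ and leaves the law of
$V_1,\ldots,V_j$ unchanged. By~\eqref{eq:mix}, the
invariant~\eqref{eq:invariant} at $x$ and at $c$, and Cauchy--Schwarz,
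\[
 \E\bigl[\Phi(X_{j+1}(x))\bigm|V_{j+1}\bigr]
 \ge\gamma j+\frac12\Delta(x,c)^2.
\]
With probability at least $1/64$ we have $\norm{c-x}_{j+1}>\rho$, and then
$\Delta(x,c)>1/2$ by~\eqref{eq:separate}. Therefore
\[
 \E\,\Phi(X_{j+1}(x))\ge\gamma j+\frac1{64}\cdot\frac18=\gamma(j+1).
\]
This completes round $j+1$.

\medskip\noindent\emph{Step 4: every point becomes an almost-period.}
Let $x\in N$. After $R$ rounds, \eqref{eq:range} and~\eqref{eq:invariant}
give
\[
 \gamma R\,\Pr\bigl(0\in X_R(x)\bigr)\ge\gamma R-\log K\ge\frac{\gamma R}2.
\]
So with probability at least $1/2$ we can write $x=w+v$ with
$\norm w_R\le\rho_R$ and $v\in U_R$. On the complementary event put $v=0$.
Given $V_1,\ldots,V_R$, use \eqref{eq:box} to choose $g,g'$ with law
$\beta_R$ such that $g'=g+v$ with probability at least $3/4$. Draw $f$ from
$\phi$ independently, and put $Z=f+g$ and $Z'=f+g'$. Both have conditional
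law $P_R$, and $\norm{Z'-Z-x}_R\le\rho_R$ with probability at least $3/8$.
For the smoothing $S_{R+1}$ from Step~2, Lemma~\ref{lem:amplify} yields
\[
 \norm x_{R+1}\le\ell\rho_R+2^{1-\ell}
 \le\rho_{R+1}=(13R^2)^{R+1}2^{-R^2}\le\frac1{10}.
\]
Here we used $13R^2\le2^{R/4}$, which holds for $R\ge2^{10}$.

Lemma~\ref{lem:chang} now applies to every dissociated subset of $N$. Since
$93\log(24R)\le R$ for $R\ge2^{10}$,
\[
 \dim N\le30R^4(R+1)h
 \le31R^5\log|F|+93R^6b\log(24R)\le R^7\bigl(b+\log|F|\bigr).
\]
The theorem follows from $R\le2^{11}\log K$.
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}
In this section $A$ is an NUS set with $0\in A$, and
\[
 n=|A|,\qquad C=2^{182},\qquad Q=C\sqrt n.
\]
We shall prove by induction on $k$ that
\begin{equation}\label{eq:support}
 |N(s)|\ge n(k/Q)^3\qquad\text{for every rigid $s$ of length $k$}.
\end{equation}
The exponent is taken larger than two for the following reason. If a
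counterexample has $k$ far below $Q$, then $\sqrt{|N(s)|}$ is smaller than
$k$ by a power of $Q/k$. This saving outweighs the logarithmic factors in
Theorem~\ref{thm:compression}.

\begin{lemma}[Growth of short sumsets]\label{lem:growth}
Let $0<t\le Q$, and suppose that \eqref{eq:support} holds for all integers
$1\le k\le t$. Then
\[
 \sum_{k\le t}r_k\le(\ee Q/t)^{3t},
 \qquad|tA|\le(2\ee Q/t)^{6t}.
\]
\end{lemma}
\begin{proof}
Lemma~\ref{lem:rigid}(ii) gives $r_k\le(Q/k)^3r_{k-1}$, and hence
$r_k\le(Q^k/k!)^3$, for $1\le k\le t$. The first estimate follows because
\[
 \sum_{k\le t}\frac{Q^k}{k!}
 \le\Bigl(\frac Qt\Bigr)^t\sum_{k\le t}\frac{t^k}{k!}
 \le\Bigl(\frac{\ee Q}t\Bigr)^t.
\]
It also holds with $2^{-j}t$ in place of $t$. Iterating
Lemma~\ref{lem:rigid}(iii), we obtain
\[
 \log|tA|\le\sum_{j\ge0}3\cdot2^{-j}t\log\frac{2^j\ee Q}t
 =6t\log\frac{2\ee Q}t.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:support}
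If $n\le(\log p)^2/1000$, then \eqref{eq:support} holds for all $k\ge1$.
\end{proposition}
\begin{proof}
Let $s$ be a counterexample whose length $k$ is as small as possible. If
$k\ge2$, Lemma~\ref{lem:rigid}(i) provides a rigid element $s'$ of length
$k-1$. Since $|N(s')|\le n$, applying \eqref{eq:support} to $s'$ gives
$k-1\le Q$. Thus $\theta=k/Q\le2$ in all cases.

\medskip\noindent\emph{The parameters.}
Put $b=\lceil\sqrt{n\theta^3}\,\rceil$ and $L=k/b$. As
$1\le|N(s)|<n\theta^3$, we have
\[
 |N(s)|\le b^2,\qquad\sqrt{n\theta^3}\le b\le2\sqrt{n\theta^3}.
\]
In particular $5b<30\sqrt n<\log p$. Moreover,
\begin{equation}\label{eq:L}
 L\ge\frac C{2\sqrt\theta}>2^{180},
 \qquad\frac Qb\le\frac C{\theta^{3/2}}\le L^3.
\end{equation}
It follows that $b\le k/2\le Q$. By Lemma~\ref{lem:rigid}(iv), there is
$N\subseteq A$ of size at most $b^2$ and defect at most $b$ with
$\dim N\ge k/2$.

\medskip\noindent\emph{The auxiliary set.}
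Put $K=L^{24}$. Since $b<k$, Lemma~\ref{lem:growth} applies with $t=b$.
Together with \eqref{eq:L} it gives
\[
 |bA|\le(2\ee L^3)^{6b}\le K^b.
\]
The $b$ ratios $|(i+1)A|/|iA|$, for $0\le i<b$, have product $|bA|$, so one
of them is at most $K$. For that $i$ take $F=iA$. Then
\[
 |F+(N\cup\{0\})|\le|F+A|\le K|F|,\qquad\log|F|\le b\log K.
\]

\medskip\noindent\emph{Closing the induction.}
Theorem~\ref{thm:compression} gives $k/2\le2^{78}b(\log K)^8$, and hence
\[
 L\le2^{79}(24\log L)^8\le2^{119}(\log L)^8.
\]
But $L/(\log L)^8$ is increasing for $L\ge\ee^8$, and at $L=2^{180}$ it
exceeds $2^{180}/2^{56}=2^{124}$. This contradicts~\eqref{eq:L}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n\le(\log p)^2/1000$. Translation preserves the NUS
property, so by Lemma~\ref{lem:diameter} we may also assume that $0\in A$
and $|(\log_2q)A|\ge q$ for some $q\ge p$.

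Since $|N(s)|\le n$, Proposition~\ref{prop:support} shows that no rigid
element has length greater than $Q$. Lemma~\ref{lem:growth} with $t=Q$
therefore gives
\[
 \sum_{k\ge0}r_k\le\ee^{3Q},\qquad\log|QA|\le6Q\log(2\ee)\le11Q.
\]
For $x\ge1$, apply Lemma~\ref{lem:rigid}(iii) a total of
$\lceil\log_2x\rceil$ times to obtain
\[
 \log|(xQ)A|\le3Q\lceil\log_2x\rceil+11Q\le Q(14+3\log_2x).
\]
Take $x=(\log_2q)/Q$. If $x\ge1$, the left side is at least
$\log q=xQ\log2$, so
\[
 x\log2\le14+3\log_2x.
\]
This inequality fails for every $x\ge64$. Hence $x<64$ in all cases, and
\[
 \log p\le\log_2q<64Q=2^{188}\sqrt n.
\]
Squaring proves the theorem.
\end{proof}

Theorem~\ref{thm:main} and the upper bound in \eqref{eq:HY} place
$m(p)/(\log p)^2$ between $2^{-376}$ and $1/(2(\log3)^2)+o(1)$. Our
argument does not identify a leading constant.

\begin{question}
Does $m(p)/(\log p)^2$ converge as $p\to\infty$ along the primes, and if
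so, what is its limit?
\end{question}

\end{document}
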